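\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\cE}{\mathcal{E}}
\title[Magnitudes of Balls]{On the Magnitudes of Euclidean Balls in All Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Barcel\'o and Carbery proved that the magnitude of a Euclidean ball of odd dimension is rational in the radius. We determine the magnitude of the ball in every dimension, both as a quotient of two explicit entire series and in terms of one solution of the third Painlev\'e equation. In even dimensions it is not rational, and indeed is not a classical function in the sense of Umemura. We deduce that balls have the largest magnitude among compact sets of given mean width. We also show that the formula conjectured by Leinster and Willerton for convex sets holds only for points, segments and three-dimensional balls.
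\end{abstract}

\maketitle

\section{Introduction}

\subsection{Magnitude and the convex magnitude conjecture.}
Magnitude is a numerical invariant of metric spaces due to Leinster \cite{Le}. For a nonempty compact set $X\subseteq\R^n$ it is given (see \cite{Me1}) by
\begin{equation}\label{def}
\frac1{|X|}=\inf_{\mu(X)=1}\cE(\mu),\qquad \cE(\mu):=\iint e^{-|x-x'|}\dd\mu(x)\dd\mu(x'),
\end{equation}
where $\mu$ runs over the finite signed Borel measures on $X$. Leinster and Willerton \cite{LW} conjectured that for convex $X$
\begin{equation}\label{LW}
|tX|=\sum_{i=0}^n\frac{V_i(X)}{i!\,\omega_i}\,t^i\qquad(t>0),
\end{equation}
where the $V_i$ are the intrinsic volumes and $\omega_i$ is the volume of the unit ball of $\R^i$. The first case to test is the closed ball $B_R\subseteq\R^n$ of radius $R$. We write
$$M(R)=M_n(R):=|B_R|,\qquad m:=\frac{n+1}2 .$$

\subsection{Earlier work.}
By \cite{Le} and \cite[Theorem 1]{BC},
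\begin{equation}\label{vol}
M(R)\ge R^n/n!\qquad\text{and}\qquad R^{-n}M(R)\to1/n!\ \text{ as }R\to\infty .
\end{equation}
For odd $n$, Barcel\'o and Carbery \cite{BC} computed $M_n$ by solving an exterior problem for the differential operator $(I-\Delta)^m$. They found that $M_n$ is rational, and that \eqref{LW} holds for balls when $n=3$ but fails when $n=5$. They asked what happens in even dimensions, where the operator is nonlocal, and whether every convex body of odd dimension has a rational magnitude function. Willerton \cite{Wi} then expressed $M_n$, for odd $n$, as a quotient of Hankel determinants.

For smooth domains, Gimperlein and Goffeng \cite{GG1} obtained an expansion of $|tX|$ as $t\to\infty$ in odd dimensions, and in \cite{GG2} they related its fourth term to the Willmore energy. With Louca \cite{GGL} they extended the expansion to all dimensions. For the disc they showed that $M_2$ is meromorphic on $\C\setminus\{0\}$, that $M_2(R)=\frac12R^2+\frac32R+\frac98+O(R^{-1})$, and, with computer assistance, that $M_2$ is not a polynomial. At small scales, Meckes \cite{Me3} bounded magnitude from above by a combination of intrinsic volumes and computed $M_n'(0)$ for odd $n$. Pendyala \cite{Pe} identified the derivative of $|tX|$ at $t=0$ in general, proving a conjecture of Roff and Willerton \cite{RW}. To our knowledge, the magnitude of an even-dimensional ball of positive dimension has not previously been determined.

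\subsection{Main results.}
Let ${\rm d}\theta$ be the uniform probability measure on $\mathbb S^{n-1}$, and put
$$\gamma_j:=\Big(\int|\theta_1|^j\dd\theta\Big)^{-1}=\frac{\sqrt\pi\,\Gamma(\frac{n+j}2)}{\Gamma(\frac n2)\Gamma(\frac{j+1}2)},\qquad a:=\gamma_1=\frac{n\omega_n}{2\omega_{n-1}}.$$
The $\gamma_j$ grow polynomially, and
\begin{equation}\label{rec}
\gamma_0=1,\qquad (j+1)\gamma_{j+2}=(j+n)\gamma_j .
\end{equation}
For odd $p=2i+1\geq1$ and all $q\ge0$ define
\begin{align*}
u^+_p&:=\frac{(-1)^{i+1}}{a\,p!}\binom{m-1}{i},& v^+_q&:=\frac{(-1)^q(q+n+1)\gamma_{q+1}}{q!},\\
u^-_p&:=\frac{p-n}{p}\,u^+_p,& v^-_q&:=\frac{(-1)^q(q+1)\gamma_{q+1}}{q!}.
\end{align*}
Set $u^-_0:=-1$, and let all other $u^\pm_p$ with $p$ even be zero.

\begin{theorem}\label{series}
For every $n\ge1$ the two series
$$\tau_\pm(R):=1+\sum_{k\ge1}\ \sum_{\substack{0\le p_1<\dots<p_k\\0\le q_1<\dots<q_k}}\frac{\prod_{i<j}(p_j-p_i)^2(q_j-q_i)^2}{\prod_{i,j}(p_i+q_j+1)^2}\prod_{i=1}^ku^\pm_{p_i}v^\pm_{q_i}R^{p_i+q_i+1}$$
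define entire functions without zeros on $[0,\infty)$, and
$$|B_R|=\frac{\tau_+(R)}{\tau_-(R)}.$$
\end{theorem}

Each power of $R$ occurs in only finitely many terms. The theorem continues $M$ meromorphically to the whole plane. The same function is also determined by a differential equation.

\begin{theorem}\label{pain}
For every $n\ge1$ the third Painlev\'e equation
\begin{equation}\label{P3}
y''=\frac{y'^2}{y}-\frac{y'}R+\frac{y^2+1-2n}{R}+y^3-\frac1y
\end{equation}
has exactly one solution which is holomorphic at $0$ and satisfies $y(0)=a$. This solution is meromorphic on $\C$, is finite and positive on $[0,\infty)$, and
\begin{equation}\label{My}
|B_R|=1+\int_0^Ry(r)\exp\Big(\int_0^r\big(y-y^{-1}\big)\Big)\dd r .
\end{equation}
In the other direction, $y=(2nM'-RM'')/(2nM-2RM')$.
\end{theorem}

One might hope for a formula in more familiar functions. A function is \emph{classical} in the sense of Umemura (see \cite{Mu}) if it is obtained from rational functions in finitely many steps of the following kinds: arithmetic, differentiation, integration, solution of algebraic or linear differential equations with known coefficients, and substitution into abelian functions. Elementary, Bessel, hypergeometric and elliptic functions are all classical.

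\begin{theorem}\label{dich}
The function $M_n$ is rational if and only if $n$ is odd. If $n$ is even then $M_n$ is not classical.
\end{theorem}

Our approach also gives sharp information about other sets. Let $w(\theta)$ be the width of $X$ in the direction $\theta$, and let $\bar w=\int w\dd\theta$ be its mean width.

\begin{theorem}\label{ury}
The function $M^{1/n}$ is concave on $[0,\infty)$, and
\begin{equation}\label{bounds}
\max\Big\{\Big(1+\frac Rm\Big)^n,\frac{(R+n/a)^n}{n!}\Big\}\le M(R)\le\min\Big\{\Big(1+\frac{aR}n\Big)^n,\frac{(R+m)^n}{n!}\Big\}.
\end{equation}
Every nonempty compact set $X\subseteq\R^n$ satisfies
\begin{equation}\label{width}
|X|\le\Big(\int\frac{{\rm d}\theta}{M(w(\theta)/2)}\Big)^{-1}\le M(\bar w/2),
\end{equation}
and if $|X|=M(\bar w/2)$ then the convex hull of $X$ is a ball.
\end{theorem}

Thus balls maximise magnitude for given mean width, and hence also for given diameter. Finally, we determine exactly when \eqref{LW} holds, and we answer the second question of Barcel\'o and Carbery in the negative.

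\begin{theorem}\label{class}
{\rm(i)} A nonempty compact convex set satisfies \eqref{LW} if and only if it is a point, a segment or a three-dimensional ball.

{\rm(ii)} Let $n\ge3$, and let $X_\epsilon\subseteq\R^n$ be the solid ellipsoid with semi-axes $1,1,\epsilon,\dots,\epsilon$. For all but countably many $\epsilon>0$, the function $R\mapsto|RX_\epsilon|$ is not rational.
\end{theorem}

\subsection{Methods and structure of the paper.}
In Section \ref{sec:red} we write $e^{-|x|}$ as an average of functions of $\theta\cdot x$, which is Matheron's turning bands device \cite{Ma}. This replaces the ball by an interval and removes the distinction between odd and even $n$. The resulting Wiener--Hopf operator has a symbol whose determinants were studied asymptotically by Basor and Ehrhardt \cite{BE}.

Section \ref{sec:series} proves Theorem \ref{series}. Series of this shape are known for Painlev\'e tau functions \cite{GIL,GL} and suggested the form of the answer, but our derivation is direct. Section \ref{sec:pain} proves Theorem \ref{pain}. It combines Krein's idea of varying the interval (see \cite{GK}) with Latta's method \cite{La} for kernels satisfying a differential equation with linear coefficients. Latta's method led Myers \cite{My} to the third Painlev\'e equation in a scattering problem.

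Section \ref{sec:conc} establishes concavity, Section \ref{sec:even} proves Theorem \ref{dich}, and Section \ref{sec:gen} treats general sets. Examples and remarks are in Sections \ref{sec:ex} and \ref{sec:rem}.

\section{Reduction to an interval}\label{sec:red}

Define an entire function $g$, and two even functions on $\R$, by
$$g(t):=\sum_{j\ge0}\gamma_j\frac{(-t)^j}{j!},\qquad G(t):=g(|t|),\qquad\kappa(t):=\frac{g''(|t|)}{2a}.$$

\begin{lemma}\label{kernel}
We have $\int G(\theta\cdot x)\dd\theta=e^{-|x|}$ for $x\in\R^n$, and
\begin{equation}\label{four}
G(t)=\frac{2a}\pi\int_0^\infty\cos(kt)\frac{k^{n-1}}{(1+k^2)^m}\dd k .
\end{equation}
As distributions on $\R$,
\begin{equation}\label{Gode}
G''=-2a(\delta_0-\kappa),\qquad tG'''+G''-tG'-nG=0 .
\end{equation}
\end{lemma}

\begin{proof}
The first identity follows by termwise integration. Let $\tilde G$ be the right side of \eqref{four}. A beta integral gives $\tilde G(0)=1$. The Fourier transform of $e^{-|x|}$ is a multiple of $(1+|\xi|^2)^{-m}$, so inversion in polar coordinates gives $\int\tilde G(\theta\cdot x)\dd\theta=e^{-|x|}$. This proves \eqref{four} if $n=1$. If $n\ge2$ it says that
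$$\int_0^r(G-\tilde G)(t)\,(r^2-t^2)^{(n-3)/2}\dd t=0\qquad(r>0),$$
and $G=\tilde G$ by uniqueness for Abel's equation.

The formula for $G''$ holds because $g'(0)=-a$. By \eqref{rec} we have $(tg'')'=tg'+ng$. Since $tG''=tg''(|t|)$ is locally Lipschitz, the last identity follows.
\end{proof}

For a compactly supported real measure $\nu$ on $\R$ put $E(\nu):=\iint G(s-t)\dd\nu(s)\dd\nu(t)$. By \eqref{four}, $E(\nu)>0$ unless $\nu=0$. If $\mu_\theta$ denotes the image of $\mu$ under $x\mapsto\theta\cdot x$, then
\begin{equation}\label{avg}
\cE(\mu)=\int E(\mu_\theta)\dd\theta .
\end{equation}
The operator $T_R\phi:=\phi-\kappa*\phi$ on $L^2(-R,R)$ has symbol $(k^2/(1+k^2))^m$. It is strictly positive and differs from $I$ by a compact operator, so it is coercive. Hence, if $\eta$ is a measure of mass zero on $[-R,R]$ and $\phi(t)=\eta((-\infty,t])$, then
\begin{equation}\label{coer}
E(\eta)=2a\langle T_R\phi,\phi\rangle\ge c_R\|\phi\|_2^2,\qquad c_R>0 .
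\end{equation}

\begin{proposition}\label{weight}
For $R>0$ there is a measure
$$\nu_R=\beta(R)(\delta_R+\delta_{-R})+f(R,t)\mathbf 1_{[-R,R]}(t)\dd t$$
such that $G*\nu_R=1$ on $[-R,R]$. Here $f$ is even in $t$, the function $f(R,Rs)$ is smooth on $[0,\infty)\times[-1,1]$, and $\beta$ is smooth and nonvanishing on $[0,\infty)$ with $\beta(0)=1/2$. The mass of $\nu_R$ is $M(R)$, and every measure $\nu$ of mass one on $[-R,R]$ satisfies
\begin{equation}\label{pyth}
E(\nu)=\frac1{M(R)}+E\Big(\nu-\frac{\nu_R}{M(R)}\Big).
\end{equation}
\end{proposition}

\begin{proof}
Let $f_0$ be the solution, necessarily even, of
$$T_Rf_0(t)=\frac{g''(R-t)+g''(R+t)}{2a}.$$
After the substitution $t=Rs$, the operator $I-T_R$ becomes
$$\phi\mapsto\frac R{2a}\Big(\int_{-1}^sg''(R(s-r))\phi(r)\dd r+\int_s^1g''(R(r-s))\phi(r)\dd r\Big).$$
This maps $C^j[-1,1]$ to $C^{j+1}[-1,1]$ and depends analytically on $R$. By the Fredholm alternative the rescaled $T_R$ is invertible on each $C^j[-1,1]$ for every $R\ge0$. Thus $f_0(R,Rs)$ is smooth.

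Put $\nu^0=\delta_R+\delta_{-R}+f_0\dd t$. By \eqref{Gode}, $(G*\nu^0)''=0$ on $(-R,R)$. Being even and continuous, $G*\nu^0$ equals a constant $c(R)$ on $[-R,R]$. The function $c$ is smooth with $c(0)=2$, and it does not vanish since $c\,\nu^0(\R)=E(\nu^0)>0$. Take $\nu_R=\nu^0/c$. Its mass is $\tilde M=E(\nu_R)>0$, and expanding the quadratic form gives \eqref{pyth} with $\tilde M$ in place of $M$. By \eqref{def} and \eqref{avg}, $M\le\tilde M$.

For the reverse inequality, let $\varphi$ be smooth, even, of integral one and supported in $[-R,R]$. The function $\widehat\varphi(\sqrt{\zeta\cdot\zeta})$ is entire on $\C^n$, and $|{\rm Im}\sqrt{\zeta\cdot\zeta}|\le|{\rm Im}\,\zeta|$. By the Paley--Wiener theorem it is the Fourier transform of a smooth function supported in $B_R$, all of whose projections equal $\varphi$. So $1/M\le E(\varphi)$. Contracting and mollifying $\nu_R/\tilde M$ produces such $\varphi$ with $E(\varphi)\to1/\tilde M$.
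\end{proof}

\section{A formula for the magnitude of a ball}\label{sec:series}

In this section we prove Theorem \ref{series}. Write $\nu_R/M=\delta_0+\phi'$, with $\phi$ odd and supported in $[-R,R]$. Then $G+G'*\phi=1/M$ on $[-R,R]$. Differentiating gives $2aT_R\phi=G'$, and evaluating at $0$ gives $1/M=1-2\int_0^Rg'\phi$. On odd functions $T_R$ acts as the operator $I-K$ on $L^2(0,R)$, where $K(s,t)=\kappa(s-t)-\kappa(s+t)$. Hence
\begin{equation}\label{resolv}
\frac1M=1-\frac1a\big\langle(I-K)^{-1}g',g'\big\rangle .
\end{equation}

We separate $K$ into an entire part and a Volterra part. Let
$$L(s,t):=\frac{g''(t-s)-g''(t+s)}{2a}=\frac1a\sum_{q\ge0}\frac{(-t)^q}{q!}\sum_{p\ {\rm odd}}\gamma_{p+q+2}\frac{s^p}{p!}.$$
The kernel $K-L$ vanishes for $t>s$, and for $t<s$ it equals
$$-\frac1a\sum_{l\ge0}\gamma_{2l+3}\frac{(s-t)^{2l+1}}{(2l+1)!}.$$
Let $J\psi(s)=\int_0^s\psi$. By \eqref{rec} we have $\gamma_{2l+1}=a\binom{m+l-1}l$, and therefore
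$$I-K=V-L,\qquad V:=\frac1a\sum_{l\ge0}\gamma_{2l+1}J^{2l}=(I-J^2)^{-m}.$$
Since $J$ is quasinilpotent, these power series in $J$ converge and may be multiplied formally.

\begin{lemma}\label{euler}
For $j\ge2$,
$$V^{-1}\sum_{p\ {\rm odd}}\gamma_{p+j-1}\frac{s^p}{p!}=-a(j-1)\gamma_j\sum_{p\ {\rm odd}}\frac{u_p^+s^p}{p+j-2}.$$
\end{lemma}

\begin{proof}
Let $U(\zeta)=\sum_i\gamma_{j+2i}\zeta^i$. The recurrence \eqref{rec} says that
$$(1-\zeta)\big(2\zeta U'+(j-1)U\big)-2m\zeta U=(j-1)\gamma_j,$$
that is, $(2\zeta\partial_\zeta+j-1)\big[(1-\zeta)^mU\big]=(j-1)\gamma_j(1-\zeta)^{m-1}$. Consequently
$$(1-\zeta)^mU(\zeta)=(j-1)\gamma_j\sum_{i\ge0}\binom{m-1}i\frac{(-\zeta)^i}{2i+j-1}.$$
Put $\zeta=J^2$ and apply both sides to the function $s$.
\end{proof}

Introduce the operators $K_\pm$ on $L^2(0,R)$ with kernels
$$K_\pm(s,t):=\sum_{p,q\ge0}\frac{u^\pm_pv^\pm_q}{p+q+1}\,s^pt^q .$$
They are absolutely convergent sums of rank-one operators. Lemma \ref{euler} with $j=q+3$, together with $(q+2)\gamma_{q+3}=(q+n+1)\gamma_{q+1}$, gives $-V^{-1}L=K_+$. So $I+K_+=V^{-1}(I-K)$ is invertible.

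The even part of $g'$ is $-aV1$, and its odd part is covered by Lemma \ref{euler} with $j=2$. Thus
$$-\frac1aV^{-1}g'(s)=1+n\sum_{p\ {\rm odd}}\frac{u_p^+s^p}p,\qquad\text{while}\qquad g'(t)=-\sum_{q\ge0}\frac{v_q^-}{q+1}t^q .$$
Since
$$\frac{q+n+1}{p+q+1}-\frac np=\frac{(q+1)(p-n)}{p(p+q+1)},$$
we obtain $K_+(s,t)-a^{-1}(V^{-1}g')(s)g'(t)=K_-(s,t)$. By the determinant formula for a rank-one perturbation, \eqref{resolv} becomes
$$\frac1M=1-\frac1a\big\langle(I+K_+)^{-1}V^{-1}g',g'\big\rangle=\frac{\det(I+K_-)}{\det(I+K_+)}.$$
In particular neither determinant vanishes.

Now insert the series for $K_\pm$ into Fredholm's expansion and use the Cauchy--Binet formula. The result is
$$\det(I+K_\pm)=1+\sum_{k\ge1}\ \sum_{\substack{p_1<\dots<p_k\\q_1<\dots<q_k}}\det\Big(\frac{u^\pm_{p_i}v^\pm_{q_j}}{p_i+q_j+1}\Big)\det\Big(\frac{R^{p_i+q_j+1}}{p_i+q_j+1}\Big),$$
which is $\tau_\pm(R)$ by Cauchy's determinant formula. The Cauchy determinant is at most $1$, because $(p_j-p_i)(q_j-q_i)\le(p_j+q_i+1)(p_i+q_j+1)$. Hence for all $R\in\C$ the series is dominated by the convergent product
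$$\prod_p\big(1+|u_p^\pm||R|^p\big)\prod_q\big(1+|v_q^\pm||R|^{q+1}\big).$$
This completes the proof of Theorem \ref{series}. The lowest terms give $M'(0)=a$.

\section{Varying the radius}\label{sec:pain}

In this section we prove Theorem \ref{pain}. Write $\nu=\nu_R$. On distributions, a dot denotes $\partial_R$ and a prime denotes $\partial_t$. Let
$$e_j(\varphi):=\varphi^{(j)}(R)+(-1)^j\varphi^{(j)}(-R).$$
Consider distributions $\sigma=\sum_{j=0}^3c_je_j+\psi\mathbf 1_{[-R,R]}$ with $\psi$ smooth and even. Call $\sigma$ \emph{null} if $G*\sigma=0$ on $(-R,R)$. If $\sigma$ is null and $c_1=c_2=c_3=0$, then $\sigma$ is a measure with $E(\sigma)=0$, and so $\sigma=0$.

\begin{lemma}\label{lax}
Let $b:=2\dot\beta/\beta$ and $\eta:=(t\nu)'''-(t\nu)'+n\nu$. For each $R>0$ there is a number $Q(R)$ such that
\begin{equation}\label{pair}
\ddot\nu=\nu''+b\dot\nu,\qquad \eta+R\dot\nu''-\tfrac12Rb\,\nu''=Q\dot\nu .
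\end{equation}
\end{lemma}

\begin{proof}
Differentiating the identity $G*\nu=1$ in $R$ and in $t$ shows that $\dot\nu$, $\ddot\nu$, $\nu''$ and $\dot\nu''$ are null. Put $u=G*\nu$. Since $(tG^{(j)})*\nu=tu^{(j)}-G*(t\nu)^{(j)}$, convolving the second equation in \eqref{Gode} with $\nu$ gives
$$G*\big[(t\nu)'''-(t\nu)'\big]=tu'''+u''-tu'-nu .$$
The right side equals $-n$ on $(-R,R)$, so $\eta$ is null too.

Write $f_*=f(R,R)$. Using $\dot e_j=e_{j+1}$, $e_j''=e_{j+2}$ and integration by parts, we find, up to terms of lower order,
\begin{align*}
\dot\nu&=\beta e_1+(\dot\beta+f_*)e_0+\cdots,&\ddot\nu&=\beta e_2+(2\dot\beta+f_*)e_1+\cdots,\\
\nu''&=\beta e_2+f_*e_1+\cdots,&\dot\nu''&=\beta e_3+(\dot\beta+f_*)e_2+\cdots,\\
\eta&=-R\beta e_3-Rf_*e_2+\cdots.
\end{align*}
Thus $\ddot\nu-\nu''-b\dot\nu$ is null with $c_1=c_2=c_3=0$, and so it vanishes. The left side of the second identity in \eqref{pair} is null with $c_2=c_3=0$. Since $\beta\ne0$, it is a multiple of $\dot\nu$.
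\end{proof}

Testing \eqref{pair} against the function $1$ gives $M''=bM'$ and $nM=QM'$. As $M'(0)=a$ and $\beta(0)=1/2$, it follows that
\begin{equation}\label{Q}
M'=4a\beta^2>0,\qquad Q=\frac{nM}{M'},\qquad Q'=n-bQ .
\end{equation}
Next test \eqref{pair} against $\cosh t$. With $F(R):=\int\cosh t\dd\nu_R$ and $P:=Q-R$, we get
$$F''=F+bF',\qquad PF'=\big(n-\tfrac12Rb\big)F .$$
The first equation reads $(F'/M')'=F/M'$. Since $F=M+O(R^2)$, we have $F(0)=1$ and $F'(0)=a$. So $F$ and $F'$ are positive on $[0,\infty)$. Therefore $y:=F'/F$ is positive, $y(0)=a$, and
\begin{equation}\label{ric}
y'+y^2=1+by,\qquad Rb=2n-2Py .
\end{equation}
The second of these equations is the stated expression for $y$ in terms of $M$. By Theorem \ref{series}, it shows that $y$ is meromorphic on $\C$ and holomorphic at $0$. The first gives $M''/M'=y'/y+y-y^{-1}$, and integrating twice yields \eqref{My}.

Eliminating $b$ from \eqref{Q} and \eqref{ric}, we arrive at the system
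\begin{equation}\label{sys}
\begin{aligned}
Ry'&=R(1-y^2)+2ny-2Py^2,\\
RP'&=2P(P+R)y-2nP-(n+1)R .
\end{aligned}
\end{equation}
Put $W=2Py^2$. The first equation says that $W=R(1-y^2-y')+2ny$. The two equations together give
$$W'=\frac{W}{Ry}(2R+2ny-W)-2(n+1)y^2=\frac Wy(1+y^2+y')-2(n+1)y^2 .$$
Substituting the expression for $W$ on both sides produces \eqref{P3}.

For uniqueness, write \eqref{P3} as
$$Ryy''-Ry'^2+yy'=y^3+(1-2n)y+R(y^4-1).$$
If $y=\sum y_jR^j$, the coefficient of $R^j$ expresses $(j+1)^2y_0y_{j+1}$ as a polynomial in $y_0,\dots,y_j$. This completes the proof of Theorem \ref{pain}.

\section{Concavity}\label{sec:conc}

When $n=1$ we have $M=1+R$ and $P=y=1$. In higher dimensions the following holds.

\begin{proposition}\label{mono}
If $n\ge2$ then $P$ increases strictly on $[0,\infty)$ from $n/a$ to $m$, and $y(R)\to1$ as $R\to\infty$.
\end{proposition}

\begin{proof}
\emph{Positivity.} We have $P(0)=n/a>0$. By \eqref{sys}, $P'<0$ at any zero of $P$, so after a zero $P$ would remain negative. Then $M'/M>n/R$ from that point on, and $R^{-n}M$ would increase strictly, contrary to \eqref{vol}. So $P>0$.

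\emph{Finite limits.} Suppose that $P$ has a finite limit $P_\infty$. Then $y'=1-y^2+O((y+y^2)/R)$ with $y>0$, which forces $y\to1$. Hence $P'\to2P_\infty-n-1$ by \eqref{sys}, and so $P_\infty=m$.

\emph{Monotonicity.} Put $\ell_1=-b/2=(Q'-n)/(2Q)$ and $\ell_2=\ell_1+y$. By \eqref{ric},
$$\ell_2=\frac{P'+n+1}{2P},\qquad\ell_2'+\ell_2^2=\ell_1'+\ell_1^2+1.$$
Written out, the last identity is
\begin{equation}\label{Pode}
\frac{2R}{PQ}P''=\Phi+\Big(\frac{P'}{P^2}-\frac{P'+2}{Q^2}\Big)P',\qquad\Phi:=4-\frac{(n+1)^2}{P^2}+\frac{n^2-1}{Q^2}.
\end{equation}
At $R=0$ this gives $P'(0)=2n^2/a^2-n-1$. Log-convexity of $\Gamma$ gives $a^2<\pi n/2$, and hence $P'(0)>0$ for $n\ge4$. The same is true for $n=2$ and $n=3$, where $a=\pi/2$ and $a=2$ respectively. Since $P\le Q$, we also have
$$\Phi'=2P'\Big(\frac{(n+1)^2}{P^3}-\frac{n^2-1}{Q^3}\Big)-\frac{2(n^2-1)}{Q^3}<0\quad\text{whenever }P'\le0 .$$

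Suppose that $P'$ has a first zero $R_0$. There $P''\le0$, so $\Phi(R_0)\le0$ and $\Phi'(R_0)<0$. Let $(R_0,R_1)$ be the maximal interval on which $\Phi<0$. An integrating factor in \eqref{Pode} shows that $P'<0$ on this interval, so $\Phi$ decreases there, and $R_1=\infty$. Then $P$ has a finite limit, which must be $m$. Thus $\Phi\to0$, which is impossible for a negative decreasing function. So $P'>0$ throughout.

\emph{Boundedness.} If $P$ ever exceeded $m$, we would have $\Phi\ge c>0$ from then on. By \eqref{Pode}, $P''\ge cP/2-P'/R$, so $(RP')'\ge cmR/2$ and $P\ge c'R^2$ for large $R$. Then $M'/M=n/Q$ would be integrable, contrary to \eqref{vol}. So $P$ has a finite limit, and the proposition follows.
\end{proof}

From $M'/M=n/(R+P)$ we obtain
$$(M^{1/n})''=-\frac{P'M^{1/n}}{Q^2}\le0 .$$
As $M$ is strictly increasing, it follows that $1/M$ is strictly convex. Moreover $M/(R+m)^n$ is nondecreasing and $M/(R+n/a)^n$ is nonincreasing. Comparing with their values at $0$ and their limits at $\infty$ proves \eqref{bounds}.

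\section{Even dimensions}\label{sec:even}

For odd $n$, rationality is \cite[Theorem 4]{BC}. To prove Theorem \ref{dich} we may therefore take $n$ even. Since $y$ is a rational expression in $R,M,M',M''$, it suffices to show that $y$ is not classical.

\begin{lemma}\label{norat}
For even $n$, equation \eqref{P3} has no rational solution $Y$ with $Y(\infty)=1$.
\end{lemma}

\begin{proof}
Substitution in \eqref{P3} gives $Y=1+\frac{n-1}{2R}+O(R^{-2})$, so the residues of $Y$ in $\C$ sum to $(n-1)/2$. At a nonzero pole, the terms $Y''-Y'^2/Y$ and $Y^3$ must balance, so the pole is simple with residue $\pm1$. At a pole of order $k$ at the origin,
$$Y''-Y'^2/Y+Y'/R=R^{-1}Y(RY'/Y)'=O(R^{-k-1}).$$
So $Y^2/R$ and $Y^3$ must cancel to leading order, and the pole is simple with residue $-1$. Hence $(n-1)/2$ is an integer, a contradiction.
\end{proof}

With Proposition \ref{mono}, this already shows that $y$ and $M$ are not rational. Being meromorphic on $\C$, they are not algebraic either.

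\begin{lemma}\label{noexp}
For even $n$, the function $y$ belongs to neither $\C(R,e^{2R})$ nor $\C(R,e^{2iR})$.
\end{lemma}

\begin{proof}
Suppose that $y=\Theta(R,e^{cR})$, where $\Theta(R,z)$ is rational and $c\in\{2,2i\}$. Since $R$ and $e^{cR}$ are algebraically independent, $\Theta$ solves \eqref{P3} with differentiation read as $\partial_R+cz\partial_z$.

If $c=2$, expand in decreasing powers of $z$, say $\Theta=Y(R)z^k+\cdots$ with $Y\neq0$. As $y\to1$ when $R\to+\infty$, we must have $k=0$ and $Y(\infty)=1$. Letting $z\to\infty$ shows that $Y$ solves \eqref{P3}, contrary to Lemma \ref{norat}.

If $c=2i$, expand $\Theta=\sum_{j\ge k}\phi_j(z)R^{-j}$ with $\phi_j$ rational and $\phi_k\neq0$. Letting $R\to+\infty$ with $e^{2iR}$ fixed at a generic value shows that $k=0$ and $\phi_0=1$. Suppose that $\phi_j$ is the first nonconstant coefficient. The terms of order $R^{-j}$ in \eqref{P3} give
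$$-4(z\partial_z)^2\phi_j=4\phi_j+{\rm const}.$$
The Laurent expansion at $z=0$ then shows that $\phi_j$ is constant after all. So $\Theta$ is independent of $z$, again contrary to Lemma \ref{norat}.
\end{proof}

We now use the classification of Murata \cite{Mu} and Umemura and Watanabe \cite{UW} for the equation
$$Y''=\frac{Y'^2}Y-\frac{Y'}R+\frac{\alpha_1Y^2+\alpha_2}R+Y^3-\frac1Y .$$
It states that every classical solution which is not algebraic is obtained by B\"acklund transformations from a solution of a Riccati equation
$$RZ'=\epsilon_1RZ^2+(\epsilon_1\tilde\alpha_1-1)Z+\epsilon_2R,\qquad\epsilon_1,\epsilon_2=\pm1,$$
belonging to parameters with $\epsilon_1\tilde\alpha_1+\epsilon_2\tilde\alpha_2=2$. These transformations are rational in $R$, the solution and its derivative, up to multiplying $R$ by a power of $i$. They act on the parameters by sign changes, interchange and even shifts.

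In \eqref{P3} both parameters are odd integers, so $\tilde\alpha_1$ is odd. The substitution $Z=-\epsilon_1\phi'/\phi$ turns the Riccati equation into a Bessel equation of order $\tilde\alpha_1/2$, whose solutions are elementary. Hence every classical solution of \eqref{P3} is algebraic or lies in $\C(R,e^{2R})$ or $\C(R,e^{2iR})$. We have excluded all of these possibilities for $y$, and Theorem \ref{dich} is proved.

\section{General compact sets}\label{sec:gen}

\subsection{Proof of Theorem \ref{ury}.}
It remains to prove \eqref{width} and the statement about equality. A similar averaging over directions is used by Bianchi and Kelly \cite{BK} to prove the Blaschke--Santal\'o inequality, and by Carando, Galicer and Pinasco \cite{CGP} for distance integrals.

Let $h$ be the support function of $X$, and let $I_\theta=[-h(-\theta),h(\theta)]$. For $t>0$ put $R=tw(\theta)/2$, and let $\lambda_{t,\theta}$ be the image of $\nu_R/M(R)$ under the increasing affine map of $[-R,R]$ onto $I_\theta$. (If $w(\theta)=0$ it is a point mass.) Let $\cE_t$ and $E_t$ denote energies after dilation by $t$. For $\mu$ of mass one on $X$, \eqref{avg} and \eqref{pyth} give
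\begin{equation}\label{split}
\cE_t(\mu)=\int\frac{{\rm d}\theta}{M(tw(\theta)/2)}+\int E_t(\mu_\theta-\lambda_{t,\theta})\dd\theta .
\end{equation}
With $t=1$ this proves the first inequality in \eqref{width}. The second is Jensen's inequality for the convex function $1/M$.

Now let $0<t\le1$ and $j\in\{1,2\}$. By \eqref{coer} and integration by parts, measures $\eta$ of mass zero on a fixed interval satisfy $E_t(\eta)\ge ct\,|\int s^j\dd\eta|^2$. Put $\Lambda_{j,t}(\theta)=\int s^j\dd\lambda_{t,\theta}(s)$. The $j$th moment of $\mu_\theta$ lies in the finite-dimensional space $\mathcal P_j$ of homogeneous polynomials of degree $j$ in $\theta$. So \eqref{split} implies
\begin{equation}\label{stab}
\frac1{|tX|}-\int\frac{{\rm d}\theta}{M(tw(\theta)/2)}\ge ct\,{\rm dist}_{L^2(\mathbb S^{n-1})}(\Lambda_{j,t},\mathcal P_j)^2 .
\end{equation}
By symmetry, $\Lambda_{1,t}(\theta)=\frac12(h(\theta)-h(-\theta))$.

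If $|X|=M(\bar w/2)$, then $w$ is constant by strict convexity of $1/M$, and $\Lambda_{1,1}$ is linear by \eqref{stab}. So $h$ is a constant plus a linear function, and the convex hull of $X$ is a ball.

\subsection{Proof of Theorem \ref{class}(i).}
Points, segments and three-dimensional balls satisfy \eqref{LW}, by \cite{LW} and \cite{BC}. Conversely, suppose that $X$ satisfies \eqref{LW} and has dimension $n\ge2$. Both sides of \eqref{LW} are intrinsic, so we may regard $X$ as a body in $\R^n$.

\emph{The body is an ellipsoid.} We claim no novelty for this step, which concerns only the first-order term at $t=0$; compare \cite[Theorem 3.1]{Pe}, \cite[Remark 6.4]{RW} and the width bound in \cite[Proposition 3.4]{Fi}. Since $V_1(X)=a\bar w$ and $M'(0)=a$, the left side of \eqref{stab} is $O(t^2)$. Taking $j=1$ shows that $h(\theta)-h(-\theta)$ is linear, so after a translation $h$ is even. Proposition \ref{weight} then gives $\Lambda_{2,t}\to h^2$ uniformly as $t\to0$. Taking $j=2$ shows that $h^2$ is a quadratic form.

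\emph{The dimension is three.} For compact domains with smooth boundary it is proved in \cite{GG1} (for odd $n$) and \cite{GGL} (for all $n$) that
$$n!\,\omega_n|tX|={\rm Vol}(X)\,t^n+m\,{\rm Surf}(\partial X)\,t^{n-1}+O(t^{n-2})\qquad(t\to\infty).$$
Formula \eqref{LW} has $a$ in place of $m$, so $a=m$. But $a$ is irrational for even $n$, and $a^2<\pi n/2<m^2$ for $n\ge5$. Hence $n=3$.

\emph{The ellipsoid is round.} By \cite{Me2} (see also \cite[(2)]{BC}), we have $8\pi|tX|\le\|(I-\Delta)\psi\|_2^2$ for every $\psi\in H^2(\R^3)$ equal to $1$ on $tX$. Outside $tX$ take
$$\psi=e^{-r}(1+r-Hr^2),$$
where $r$ is the distance to $tX$, and $H=O(t^{-1})$ and $K=O(t^{-2})$ denote the mean and Gauss curvatures of $\partial(tX)$ at the nearest point. This function is $C^1$ across the boundary, so it is admissible. We have $\nabla r\cdot\nabla H=0$, $\Delta H=O(t^{-3})$ and $\Delta r=2H-(4H^2-2K)r+O(r^2t^{-3})$. Therefore
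$$(I-\Delta)\psi=e^{-r}\Big(2+2H(1-r)+4H^2r+(2K-6H^2)r^2+O\big(t^{-3}(1+r)^4\big)\Big).$$
The volume element is $(1+2Hr+Kr^2)\dd r\dd S$. Integration in $r$ gives the surface density
$$\int_0^\infty e^{-2r}\big(4+8H+4H^2+24H^2r+(12K-36H^2)r^2\big)\dd r=2+4H+3K-H^2,$$
with error $O(t^{-3})$. In terms of the curvatures of $\partial X$ itself, this yields
\begin{equation}\label{will}
8\pi|tX|\le{\rm Vol}(X)t^3+2\,{\rm Surf}(\partial X)t^2+4t\int_{\partial X}H+\int_{\partial X}(3K-H^2)+O(t^{-1}).
\end{equation}
Since $\pi V_1(X)=\int H$, the first three terms agree with \eqref{LW}. So $\int(3K-H^2)\ge8\pi=2\int K$, that is, $\int(H^2-K)\le0$. Every point of $\partial X$ is therefore umbilic, and $X$ is a ball.

\subsection{Proof of Theorem \ref{class}(ii).}
We first show that $|RX_\epsilon|\to M_2(R)$ as $\epsilon\to0$. Write $x=(x',x'')\in\R^2\times\R^{n-2}$. By inclusion, $|RX_\epsilon|\ge M_2(R)$.

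Choose measures $\mu_\epsilon$ of mass one on $RX_\epsilon$, even in $x''$, with $\cE(\mu_\epsilon)\le|RX_\epsilon|^{-1}+\epsilon$. The energy $\cE$ is a multiple of the squared norm of $H^{-m}(\R^n)$. So along a subsequence $\mu_\epsilon$ converges weakly to a distribution $\mu$ of mass one, supported in the planar disc of radius $R$, with $\cE(\mu)\le\lim|RX_\epsilon|^{-1}$.

Now $\widehat\mu$ is an even polynomial in $\xi''$. Since $\mu\in H^{-m}$, its degree $d$ satisfies $2d+n-2<n+1$, and so $d=0$. Convolving $\mu$ with a smooth probability density on a planar disc of radius $\delta$ therefore gives a measure of mass one on the disc of radius $R+\delta$, with no greater energy. Thus $\cE(\mu)\ge1/M_2(R+\delta)$, and the claim follows on letting $\delta\to0$.

Next, $|RX_\epsilon|$ is real analytic in $(R,\epsilon)\in(0,\infty)^2$. Indeed, for a positive diagonal matrix $A$ and a measure $\mu$ on $B_1$,
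$$\cE(A_*\mu)=\frac C{\det A}\int|\widehat\mu(\xi)|^2(1+|A^{-1}\xi|^2)^{-m}\dd\xi .$$
This is an analytic family of bounded coercive forms on the closure of such measures in $H^{-m}$. The magnitude $|AB_1|$ is the value of the dual form at the bounded functional $\mu\mapsto\mu(\R^n)$, so it is analytic in $A$.

Suppose that $|RX_\epsilon|$ were rational in $R$ for uncountably many $\epsilon$. Then for some $N$ the Wronskian of the functions $R^j$ and $R^j|RX_\epsilon|$, $0\le j\le N$, would vanish identically for uncountably many $\epsilon$, and hence for all $\epsilon$. These functions would be linearly dependent for every $\epsilon$. Normalising the coefficients and letting $\epsilon\to0$ along a subsequence would show that $M_2$ is rational, contrary to Theorem \ref{dich}.

\section{Low dimensions}\label{sec:ex}

The first terms in Theorem \ref{series} are
\begin{align*}
\tau_+&=1-\frac{n+1}4R^2+\frac{n(n+2)}{9a}R^3+\cdots,\\
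\tau_-&=1-aR+\frac{3n-1}4R^2-\Big(\frac{(n+1)a}{12}+\frac{2n(n-1)}{9a}\Big)R^3+\cdots,
\end{align*}
so that in every dimension
$$M(R)=1+aR+(a^2-n)R^2+\Big(a^3-\frac{5n-1}3a+\frac{n^2}{3a}\Big)R^3+O(R^4).$$

\subsection{Odd $n$.}
For $n=1$ the series sum to $\tau_+=(1+R)e^{-R}$ and $\tau_-=e^{-R}$. For $n=3$ the solution of \eqref{P3} is $y=(R+2)/(R+1)$, and \eqref{My} returns $1+2R+R^2+R^3/6$. For $n=5$ we have $a=8/3$, and the expansion above is $1+\frac83R+\frac{19}9R^2+\frac{163}{216}R^3+\cdots$. All three agree with the formulae computed in \cite{BC}.

\subsection{The disc.}
The magnitude of the disc is given by \eqref{My}, where
$$\boxed{\,y''=\frac{y'^2}y-\frac{y'}R+\frac{y^2-3}R+y^3-\frac1y,\qquad y(0)=\frac\pi2\,}$$
and $y$ is holomorphic at $0$. In particular
$$M_2(R)=1+\frac\pi2R+\Big(\frac{\pi^2}4-2\Big)R^2+\Big(\frac{\pi^3}8-\frac{3\pi}2+\frac8{3\pi}\Big)R^3+\cdots.$$
By \eqref{bounds}, the three terms $\frac12R^2+\frac32R+\frac98$ found in \cite{GGL} form an upper bound for $M_2(R)$ at every radius.

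\subsection{Dimension four.}
Here $a=3\pi/4$, and
$$M_4(R)=1+\frac{3\pi}4R+\Big(\frac{9\pi^2}{16}-4\Big)R^2+\Big(\frac{27\pi^3}{64}-\frac{19\pi}4+\frac{64}{9\pi}\Big)R^3+\cdots.$$

\section{Concluding remarks}\label{sec:rem}

1. The constant term in \eqref{will} is smaller than $2\int H^2$ unless $X$ is a ball. This is at variance with \cite[Theorem 2]{GG2}, according to which that term in the expansion of $8\pi|tX|$ is a fixed multiple of $\int H^2$; the ball would force the multiple to be $2$. A contribution from the Gauss curvature appears to be missing there. Either expression would lead to Theorem \ref{class}(i), and our proof does not use \cite{GG2}.

2. Theorems \ref{dich} and \ref{class} suggest that odd-dimensional balls may be the only convex sets of positive dimension with a rational magnitude function. We have not proved this, even among ellipsoids.

\end{document}
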